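\documentclass[notitlepage,twoside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=16cm,totalheight=24cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{{\mathbb C}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ov}{\overline}

\title[Existence and uniqueness in the Weyl problem]{Existence and uniqueness in the Weyl problem\\ for unbounded convex subsets of $\HH^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

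\begin{abstract}
The full boundary of a closed convex subset of $\HH^3$, ideal points included, is a sphere with a natural conformal structure. The induced metric is a complete conformal metric of curvature at least $-1$ on an open subset of this sphere. We prove that every such metric, on every open subset of $\CP^1$, comes from exactly one convex subset, up to isometry. The metric need not be smooth, and no assumption is made on the open set.

This answers a question of Schlenker. It follows that the convex hull of a quasicircle is determined by its gluing map, and that a compact hyperbolic 3-manifold with arbitrary convex boundary is determined by the metric on its boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The Weyl problem in hyperbolic space}

The Weyl problem asks which metrics occur on the boundary of a convex body, and whether the metric determines the body. For bounded subsets of $\HH^3$ the answer is classical \cite{alex,pogorelov}.

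\begin{theorem}[Alexandrov, Pogorelov]\label{tm:AP}
A smooth metric of curvature $K>-1$ on the sphere is isometric to the boundary of a compact convex subset of $\HH^3$ with smooth, strictly convex boundary. This subset is unique up to isometry.
\end{theorem}

Uniqueness fails for unbounded subsets. For instance, the convex hull of any Jordan curve at infinity is bounded by two copies of $\HH^2$. Schlenker \cite{survey,unbounded} proposed to record also the conformal structure of the full boundary. We show that this gives a complete invariant, which takes all possible values. Only the existence part of Theorem \ref{tm:AP} will be used.

\subsection{Boundary data and their realizations}

We use the Poincar\'e ball $\BB\subset\R^3$, with boundary $S^2$, and denote by $G$ the group of orientation-preserving isometries. Convex subsets of $\HH^3$ are always closed and non-empty. We write $\ov\Omega$ for the closure of $\Omega$ in $\R^3$, and $\partial_\infty\Omega=\ov\Omega\cap S^2$.

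A convex subset is \emph{solid} if it has dimension 3. Its \emph{full boundary} $\partial_0\Omega=\partial\Omega\cup\partial_\infty\Omega$ is then the boundary of $\ov\Omega$ in $\R^3$. It is \emph{flat} if it has dimension 2. In that case $\partial_0\Omega$ is the double of $\ov\Omega$, with one sheet for each side, and $\partial\Omega$ is the part of this double lying over $\HH^3$. A map to the double also defines a map to $\R^3$, denoted by the same letter. In both cases $\partial_0\Omega$ is a sphere, oriented by the exterior normal.

\begin{definition}
A \emph{boundary data} is a pair $(U,h)$, where $U\subset\CP^1$ is open and $h$ is a conformal metric on $U$, complete on each component, of curvature at least $-1$ in the sense of Alexandrov (see Section \ref{ssc:metrics}).

A \emph{weak realization} of $(U,h)$ is a solid or flat convex subset $\Omega$, together with an orientation-preserving homeomorphism $x:\CP^1\to\partial_0\Omega$ which maps $(U,h)$ isometrically onto $\partial\Omega$ and is conformal on the interior of $\CP^1\setminus U$.
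\end{definition}

Smooth complete conformal metrics with $K\geq-1$ are of course included. Weak realizations are the objects considered in \cite{unbounded}, where the following question is asked.

\begin{question}[Schlenker]\label{q:weyl}
Does every boundary data have a unique weak realization?
\end{question}

The main theorem of \cite{unbounded} gives existence when $U$ is a disjoint union of uniform quasidisks and $h$ is smooth, with curvature in $[-1+\epsilon,-\epsilon]$ and with all derivatives of the curvature bounded. It does not address uniqueness.

A weak realization is only required to be continuous along the frontier $\partial U$. The next definition asks for conformality there too.

\begin{definition}
A \emph{conformal parameterization} of $\partial_0\Omega$ is an orientation-preserving homeomorphism $x:\CP^1\to\partial_0\Omega$ which lies in $W^{1,2}(\CP^1,\R^3)$ and whose differential is almost everywhere conformal or zero. A \emph{realization} of $(U,h)$ is a weak realization which is a conformal parameterization.
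\end{definition}

\begin{proposition}\label{pr:param}
The full boundary of every solid or flat convex subset has a conformal parameterization, unique up to a M\"obius transformation of $\CP^1$. It realizes a boundary data.
\end{proposition}

\subsection{Main results}

\begin{theorem}\label{tm:main}
Every boundary data $(U,h)$ has a realization. If $x_1$ and $x_2$ are two realizations of $(U,h)$, then $x_2=g\circ x_1$ for some $g\in G$.
\end{theorem}

So solid or flat convex subsets modulo $G$ are in bijection with boundary data modulo M\"obius transformations. If $h$ is smooth and $K\not\equiv-1$, the subset is solid. The theorem also settles Question \ref{q:weyl} as it was posed.

\begin{corollary}\label{cr:weak}
The weak realizations of $(U,h)$, modulo $G$, are in bijection with the orientation-preserving homeomorphisms of $\CP^1$ that are conformal off $\partial U$, modulo post-composition by M\"obius transformations. In particular a weak realization always exists, and it is unique if and only if $\partial U$ is conformally removable.
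\end{corollary}

We give three applications. For the first, let $\partial_\infty\Omega$ be a Jordan curve. Suppose that both components of $\partial\Omega$ are parameterized isometrically by the disk of constant curvature $K$, and that the parameterizations extend to homeomorphisms of the closed disk. Their boundary values then differ by a homeomorphism of the circle, the \emph{gluing map} of \cite{BDMS}.

\begin{corollary}\label{cr:gluing}
Let $K\in[-1,0)$. Every quasisymmetric homeomorphism of the circle is the gluing map of exactly one such convex subset, up to isometry. In particular the convex hull of a quasicircle is determined by its gluing map.
\end{corollary}

A \emph{hyperbolic metric with convex boundary} on a 3-manifold is a length metric locally modelled on solid convex subsets of $\HH^3$. The boundary need not be smooth, polyhedral or pleated.

\begin{corollary}\label{cr:manifolds}
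Let $M$ be a compact, connected, oriented 3-manifold with non-empty boundary. If two hyperbolic metrics with convex boundary on $M$ induce the same length metric on $\partial M$, then they are related by an isometry which is the identity on $\partial M$.
\end{corollary}

Luo and Wu \cite[Conjecture 2]{LW} conjectured that a closed subset of $S^2$ whose components are points or round disks is determined by the metric on the boundary of its convex hull. This turns out to be false.

\begin{corollary}\label{cr:cantor}
There are uncountably many Cantor sets in $S^2$ whose convex hulls are pairwise non-congruent and have isometric boundaries.
\end{corollary}

\subsection{Related results and motivations}

\subsubsection*{Existence}
Alexandrov \cite[Ch.~XII]{alex} realized every complete planar surface of curvature at least $-1$ as a convex surface, without control at infinity. The existence part of Corollary \ref{cr:gluing} is due to Bonsante, Danciger, Maloni and Schlenker \cite{BDMS}. Equivariant smooth cases of Theorem \ref{tm:main} are treated by Chen and Schlenker \cite{CS}. Luo and Wu \cite{LW}, and recently Zhao \cite{zhao2}, study a different normalization at infinity, in which $\partial\Omega$ is connected and the components of $\partial_\infty\Omega$ are points or round disks. They reduce existence in that setting to Koebe's circle domain conjecture.

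\subsubsection*{Rigidity}
The uniqueness in Theorem \ref{tm:main} for $U=\CP^1$ is Pogorelov's rigidity theorem in $\HH^3$, which is thus reproved here. Rigidity theorems for unbounded subsets are given by Luo, Luo and Rao \cite{LLR} when the ideal boundary has zero length, and by Zhao \cite{zhao1} when it consists of countably many points and round disks, or of finitely many disks and a set of zero length.

Corollary \ref{cr:manifolds} was proved for smooth, strictly convex boundaries by Schlenker \cite{hmcb}. Prosanov obtained results for Fuchsian manifolds and for polyhedral boundaries \cite{prosanov1,prosanov2}. The case of convex cores, a conjecture of Thurston, has just been proved by Dular and Schlenker \cite{DS} by another method. Their infinitesimal rigidity theorem is not recovered here.

\subsubsection*{Methods}
The truncation of the conformal factor in Section \ref{sc:approx} comes from \cite{unbounded}. The bound on the Euclidean area of convex surfaces, and its use for equicontinuity, come from \cite{LW}. Section \ref{sc:conformal} adapts techniques from the uniformization of metric surfaces \cite{rajala,NR,tyson}.

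Index arguments for rigidity go back to Cauchy and Cohn-Vossen, and He and Schramm \cite{HS} used the fixed point index for circle domains. The closest precedent for Section \ref{sc:position} is the work of Luo, Luo, Rao and Zhao \cite[\S3]{LLRZ}. They use ``projection matches'' and coincidence indices to prove rigidity for convex hulls of countable closed sets. Here we need such an argument for arbitrary convex subsets, whose ideal boundary may be empty or may have positive area.

\subsection{Questions not considered here}

We do not treat the dual problem, where the third fundamental form is prescribed, nor the anti-de Sitter analogs listed in \cite{survey}. The uniqueness proof gives no stability estimate.

\subsection{Outline of the proofs and content of the paper}

Section \ref{sc:background} collects background material. Section \ref{sc:conformal} contains a compactness lemma for conformal parameterizations and the proof of Proposition \ref{pr:param}. In Section \ref{sc:approx} we approximate $h$ from below by smooth metrics on the sphere, and show that their realizations converge. No bound on principal curvatures is needed.

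Section \ref{sc:position} compares two realizations $x_1,x_2$ by projecting onto the intersection of the two convex subsets. We count the points $p$ at which one of $x_1(p),x_2(p)$ projects to the other. The indices of these points add up to $2$, and in generic position each index is $1$, because the projection is contracting. On the other hand, a degree argument produces three prescribed points of this kind after a suitable motion. Section \ref{sc:proofs} derives uniqueness from these two facts, and proves the corollaries.

\section{Background}\label{sc:background}

We denote by $o$ the center of $\BB$, and put $t(y)=(1-|y|^2)/2$ and $\hat y=y/|y|$. The hyperbolic metric is $t^{-2}|dy|^2$, and $d$ is the hyperbolic distance. Balls $B(y,r)$ and the Hausdorff measure $\cH^2$ are Euclidean. The Klein model is used only where this is stated; the change of models is a homeomorphism of $\ov\BB$. Convergence of convex subsets means Hausdorff convergence of their closures. The letter $C$ denotes positive constants.

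\subsection{Nearest-point projections}

For a convex subset $\Omega$, let $\pi_\Omega:\ov\BB\to\ov\Omega$ be the nearest-point projection, extended to $S^2$ using horoballs. The following facts are standard, see \cite{EM}. The point $\pi_\Omega(w)$ depends continuously on $(\Omega,w)$. If $w\notin\ov\Omega$ then $\pi_\Omega(w)\in\HH^3$, and the plane through this point orthogonal to the segment towards $w$ supports $\Omega$. A curve at distance at least $r$ from $\Omega$ has its hyperbolic length multiplied by at most $1/\cosh r$.

\begin{lemma}\label{lm:proj}
Let $\Omega$ be a convex subset containing $o$.
\begin{enumerate}
\item For all $w\in\ov\BB$, $|w-\pi_\Omega(w)|\leq4\,t(\pi_\Omega(w))$.
\item The map $\pi_\Omega$ is $2$-Lipschitz from the round sphere $S^2$ to $\R^3$.
\item If $\Omega$ is solid, then $\cH^2(\partial_0\Omega\cap B(y,r))\leq Cr^2$ for all $y$ and $r$, with a universal constant $C$.
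\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $y=\pi_\Omega(w)$; we can assume $y\neq o,w$. The angle at $y$ between $o$ and $w$ is at least $\pi/2$. So $w$ lies beyond the plane through $y$ orthogonal to $[o,y]$. This half-space has Euclidean diameter $2/\cosh d(o,y)\leq4t(y)$.

(2) By approximation we can assume that $\Omega$ is compact and smooth. Let $\zeta\in S^2$ and $y=\pi_\Omega(\zeta)$. The visual metric from $y$ has length element $2t(y)|y-\zeta|^{-2}|d\zeta|$ at $\zeta$. For this metric and the induced metric, the differential of $\pi_\Omega$ is $(\mathrm{Id}+B)^{-1}$, where $B\geq0$ is the shape operator. So its Euclidean norm is at most $2t(y)^2|y-\zeta|^{-2}\leq2$.

(3) We can assume $y\in\ov\BB$. If $r\geq t(y)/4$ then $t\leq5r$ on $B(y,r)$. By (1), $\partial_0\Omega\cap B(y,r)$ is contained in $\pi_\Omega(S^2\cap B(y,21r))$, and (2) applies. If $r<t(y)/4$, then $B(y,r)$ is a hyperbolic ball on which $t$ varies by a factor at most $2$. The hyperbolic area of the part of $\partial\Omega$ inside it is at most that of its boundary sphere.
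\end{proof}

\subsection{Sobolev homeomorphisms}

Let $f$ be a homeomorphism of class $W^{1,2}_{loc}$ between planar open sets. Then $f$ is differentiable almost everywhere \cite{LV}. Since its oscillation on a disk is attained on the boundary circle, integration over circles gives
\begin{equation}\label{eq:osc}
(\diam f(B(p,r)))^2\leq C\int_{B(p,2r)}|df|^2 .
\end{equation}
The next lemma is a form of a result of Mal\'y and Martio \cite{MM}.

\begin{lemma}\label{lm:lusin}
If $f_1,f_2$ are two such homeomorphisms defined on the same open set, then $f_2-\lambda f_1$ maps null sets to null sets, for all $\lambda\in\R$.
\end{lemma}

\begin{proof}
Let $m$ be the measure with density $1+|df_1|^2+|df_2|^2$. Let $N$ be a relatively compact null set, and $V\supset N$ an open set with $m(V)$ small. Since $m(B(p,r))\geq\pi r^2$, each $p\in N$ has arbitrarily small radii with $m(B(p,10r))\leq200\,m(B(p,r))$. Choose disjoint disks $B(p_k,r_k)\subset V$ of this kind such that the $B(p_k,5r_k)$ cover $N$. By \eqref{eq:osc}, the squared diameters of the images of the latter disks add up to at most $Cm(V)$.
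\end{proof}

\subsection{Metrics of curvature at least $-1$}\label{ssc:metrics}

Let $c$ be the round metric on $\CP^1$, and $\Delta=\operatorname{tr}\nabla^2$ its Laplacian. A length metric on a surface, of curvature at least $-1$ in the sense of Alexandrov, has isothermal coordinates by a theorem of Reshetnyak. Such a metric $h$ on $U\subset\CP^1$ is \emph{conformal} if these coordinates are holomorphic. We use the following classical facts; see \cite{reshetnyak,machigashira,richard} for the first two and \cite{alex} for the third.

\begin{enumerate}
\item[(M1)] We have $h=e^{2u}c$, where $u:U\to(-\infty,+\infty]$ is locally the sum of a superharmonic function and a continuous function, $e^{2u}\in L^1_{loc}$, and $\Delta u\leq1+e^{2u}$ as distributions. Lengths and areas are obtained by integrating $e^u$ and $e^{2u}$.
\item[(M2)] If $h$ is complete, a ball of radius $R$ has area at most $2\pi\cosh R$.
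\item[(M3)] If $\Omega$ is solid or flat, each component of $\partial\Omega$ is complete, of curvature at least $-1$.
\item[(M4)] An extreme point of $\Omega$ in $\HH^3$ has no neighborhood in $\partial\Omega$ isometric to an open subset of $\HH^2$.
\end{enumerate}
For solid $\Omega$, (M4) follows from the generalized Gauss theorem: the intrinsic curvature measure plus the area is the extrinsic curvature measure \cite[Ch.~XII]{alex}, \cite[Theorem 11]{veronelli}. Indeed an extreme point lies in arbitrarily small caps, and a cap has positive extrinsic curvature. For flat $\Omega$, the fold is the fixed set of an isometric involution, so it is geodesic wherever the metric is hyperbolic.

\section{Conformal parameterizations}\label{sc:conformal}

\subsection{A compactness lemma}

\begin{lemma}\label{lm:compact}
Let $\Omega_n\ni o$ be compact convex subsets with smooth, strictly convex boundaries, converging to a solid or flat subset $\Omega$. Let $x_n:\CP^1\to\partial\Omega_n$ be orientation-preserving conformal diffeomorphisms. Assume that three sequences $p_n^1,p_n^2,p_n^3$ have distinct limits, and that so do the $x_n(p_n^j)$. Then a subsequence of $(x_n)$ converges, uniformly and weakly in $W^{1,2}$, to an orientation-preserving homeomorphism $x:\CP^1\to\partial_0\Omega$.
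\end{lemma}

\begin{proof}
The energies $\int|dx_n|^2=2\cH^2(\partial\Omega_n)$ are bounded by Lemma \ref{lm:proj}.

\emph{Equicontinuity.} We first show, in the Klein model, that for each $\eta>0$ there is $\epsilon>0$ with the following property. For large $n$ and all $y$, any two points $y',y''\in\partial\Omega_n\setminus B(y,\eta)$ are connected in $\partial\Omega_n\setminus\ov B(y,\epsilon)$.

The intersection of $\partial\Omega_n$ with an open half-space is connected. So two points are connected in this way if the segment between them misses $\ov B(y,\epsilon)$. If $[y',y'']$ meets this ball, choose $v\in\partial\Omega_n$ at distance at least $\rho$ from the line through $y',y''$. This is possible with a fixed $\rho>0$ because $\dim\Omega\geq2$. If $\epsilon$ is small in terms of $\eta$ and $\rho$, both $[y',v]$ and $[v,y'']$ miss the ball. The property follows.

Thus a Jordan curve of small diameter on $\partial\Omega_n$ has a side of small diameter. By the Courant--Lebesgue lemma, each $p\in\CP^1$ is the center of a circle of radius in $(\delta,\sqrt\delta)$ whose image under $x_n$ has length at most $C|\log\delta|^{-1/2}$. For small $\delta$, two of the $p_n^j$ are outside this circle, so the small side is the image of the inside. This proves equicontinuity. Let $x:\CP^1\to\R^3$ be the limit of a subsequence.

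\emph{The limit collapses no continuum.} Suppose that $x=y$ on a non-trivial continuum $Z$. As $x$ is not constant, $|x-y|\geq2\eta>0$ on some closed disk $D$. Let $f$ be the function on $\R^3$ equal to $1$ on $B(y,\epsilon)$, to $0$ outside $B(y,\eta)$, and affine in $\log|\cdot-y|$ in between. For large $n$, $f\circ x_n$ is $1$ on $Z$ and $0$ on $D$. Its energy is at most $C/\log(\eta/\epsilon)$, by conformal invariance and Lemma \ref{lm:proj}(3). Letting $\epsilon\to0$ contradicts the positivity of the capacity of the pair $(Z,D)$.

\emph{The limit is a homeomorphism.} We define homeomorphisms $\iota_n:\partial\Omega_n\to S^2$ and $\iota:\partial_0\Omega\to S^2$, using the Klein model and a point $m$ in the relative interior of $\Omega$. If $\Omega$ is solid, they are the radial projections from $m$. If $\Omega$ is flat, we take it horizontal and write $y'$ for the horizontal projection of $y$. Let $\mu_n$ and $\mu$ be the gauge functions, centered at $m$, of the projections of $\Omega_n$ and $\ov\Omega$. We set
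$$\iota_n(y)=\Big(\mu_n(y')\frac{y'-m}{|y'-m|},\ \pm\sqrt{1-\mu_n(y')^2}\Big),$$
with the sign of the vertical component of the exterior normal, and define $\iota$ in the same way.

The maps $\iota_n\circ x_n$ are equicontinuous. (In the flat case their last coordinates are continuous, with equicontinuous absolute values.) A uniform limit of homeomorphisms of the sphere has connected fibers. By the previous step these fibers are points, so the limit is a homeomorphism. Its composition with $\iota^{-1}$ is the required map, and $\iota_n\circ x_n\to\iota\circ x$.
\end{proof}

\subsection{The conformal structure of the full boundary}

A \emph{conformal chart} is an orientation-preserving homeomorphism from an open subset of $\C$ onto an open subset of $\partial_0\Omega$, of class $W^{1,2}_{loc}$, whose differential is almost everywhere conformal or zero.

\begin{lemma}\label{lm:charts}
Let $\Omega$ be solid, and let $x_1,x_2$ be conformal charts with the same image. Then $\psi=x_2^{-1}\circ x_1$ is holomorphic, and $dx_1\neq0$ almost everywhere.
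\end{lemma}

\begin{proof}
We can assume $o\in\Omega$. The area formula and Lemma \ref{lm:proj}(3) show that the energy of $x_i$ on $x_i^{-1}(B(y,r))$ is at most $Cr^2$.

Let $D\Subset D'$ be disks, relatively compact in the domain of $x_1$. For small $r$, choose a maximal $r$-separated set $\{y_k\}\subset x_1(\ov D)$ and put $V_k=x_2^{-1}(B(y_k,3r))$. These sets have bounded overlap and are relatively compact in $\psi(D')$. The function $f_k=\min(1,(3-|x_2-y_k|/r)_+)$ vanishes off $V_k$ and has energy at most $C$. If $f_k=1$ on a continuum $Z$, integration along the lines orthogonal to a diameter of $Z$ gives
\begin{equation}\label{eq:diam}
\diam Z\leq\int|\nabla f_k|\leq C|V_k|^{1/2}.
\end{equation}
Define
$$F_r=\frac{|dx_1|}{r}\sum_k|V_k|^{1/2}\,1_{\{|x_1-y_k|\leq2r\}},\qquad\text{so that}\qquad\int_DF_r^2\leq C\sum_k|V_k|\leq C|\psi(D')| .$$

Let $[a,b]\subset D$ be a segment on which $x_1$ is absolutely continuous. Cut it into pieces whose images under $x_1$ have diameter $r$, apart from a last one of smaller diameter. Each image lies in some $\ov B(y_k,2r)$. So \eqref{eq:diam} gives $|\psi(b)-\psi(a)|\leq C\int_{[a,b]}F_r+o(1)$, uniformly as $r\to0$.

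Let $F$ be a weak limit of the $F_r$ in $L^2(D)$. Averaging over parallel segments, we obtain that $\psi\in W^{1,2}_{loc}(D)$ and $|d\psi|\leq CF$. Hence $\int_D|d\psi|^2\leq C|\psi(D')|$. Shrinking the disks gives $|d\psi|^2\leq C\det d\psi$ almost everywhere, so $\psi$ is quasiconformal.

In particular $d\psi\neq0$ almost everywhere. But $F=0$ almost everywhere on $\{dx_1=0\}$, so this set is null. The chain rule $dx_1=dx_2\circ d\psi$ now shows that $d\psi$ is conformal almost everywhere, and $\psi$ is holomorphic.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:param}]
Suppose that $\Omega$ is solid, with $o$ in its interior. The radial retraction onto a closed ball $B$ centered at $o$ is $1$-Lipschitz, and maps $\partial_0\Omega$ onto $\partial(\Omega\cap B)$. Approximating the sets $\Omega\cap B$, we find compact, smooth, strictly convex $\Omega_n\to\Omega$ with $\limsup\cH^2(\partial\Omega_n)\leq\cH^2(\partial_0\Omega)$. Parameterize their boundaries conformally, with a three-point normalization. Lemma \ref{lm:compact} gives a homeomorphism $x$ with $\int|dx|^2\leq2\cH^2(\partial_0\Omega)$.

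By Lemma \ref{lm:lusin}, the homeomorphism $\hat x$ preserves null sets. The inverse of the radial projection is locally Lipschitz off $\partial_\infty\Omega$ and is the identity on $\partial_\infty\Omega$. So $x$ maps null sets to $\cH^2$-null sets, and $\cH^2(\partial_0\Omega)$ is the integral of the Jacobian $J_x$. Since $|dx|^2\geq2J_x$, equality holds almost everywhere, and $x$ is conformal. By Lemma \ref{lm:charts}, every conformal chart is holomorphically related to $x$.

If $\Omega$ is flat, let $x$ be a Riemann map onto one sheet, extended by reflection. Any conformal chart is holomorphically related to $x$ away from the fold, and therefore everywhere by Morera's theorem.

Uniqueness follows in both cases. The inverse of an isothermal coordinate on $\partial\Omega$ is a conformal chart by (M1). So the pull-back of the induced metric to $x^{-1}(\partial\Omega)$ is conformal, and it is a boundary data by (M3).
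\end{proof}

\subsection{Differentiability at ideal points}

Let $x$ be a conformal parameterization, and $E=x^{-1}(\partial_\infty\Omega)$. A point $p\in E$ is \emph{regular} if $x$ is differentiable at $p$ as a map to $\R^3$, and $dx(p)$ is a complex-linear isomorphism onto $T_{x(p)}S^2$. This property is invariant under $G$.

\begin{lemma}\label{lm:regular}
If $\Omega$ is solid, almost every point of $E$ is regular.
\end{lemma}

\begin{proof}
Take $o$ in the interior of $\Omega$. Since $\hat x=x$ on $E$, Lemma \ref{lm:charts} shows that at almost every $p\in E$ the homeomorphism $\hat x$ has a non-zero complex-linear differential. We can also assume that $p$ is a density point of $E$. With $\xi=x(p)$, we then have $\dist(\zeta,\partial_\infty\Omega)=o(|\zeta-\xi|)$ for $\zeta\in S^2$.

Let $y\in\partial_0\Omega$, and write $y=\pi_\Omega(\zeta)$ with $\zeta\in S^2$. By Lemma \ref{lm:proj}(1), $|\zeta-\xi|\leq5|y-\xi|$. By Lemma \ref{lm:proj}(2), $t(y)\leq2\dist(\zeta,\partial_\infty\Omega)$. So $t(y)=o(|y-\xi|)$, and $x$ agrees with $\hat x$ to first order at $p$.
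\end{proof}

\section{Approximation by metrics on the sphere}\label{sc:approx}

In this section $(U,h)$ is a boundary data with $U\neq\emptyset$. We write $h=e^{2u}c$ and $E=\CP^1\setminus U$, and extend $u$ by $+\infty$ on $E$.

\subsection{Construction of the approximating metrics}

\begin{lemma}\label{lm:hn}
There are smooth metrics $h_n=e^{2u_n}c$ on $\CP^1$, of curvature $K_n>-1$, such that:
\begin{enumerate}
\item $h_n\leq h$ on $U$;
\item $h_n\leq n^2c$, with equality near $E$;
\item $\liminf u_n(p_n)\geq u(p)$ whenever $p_n\to p$.
\end{enumerate}
\end{lemma}

The proof uses a non-smooth form of Yau's Schwarz lemma \cite{yau}.

\begin{lemma}\label{lm:blowup}
The function $u$ is lower semi-continuous on $\CP^1$.
\end{lemma}

\begin{proof}
We must show that $u\to+\infty$ at each $a\in E$. Choose disjoint closed disks $D,D'\subset U$ with centers $b,b'$. Let $e^{2u_0}c$ be a multiple of the hyperbolic metric of $\CP^1\setminus\{a,b,b'\}$, so small that $u_0<u$ near $\partial D\cup\partial D'$ and $\Delta u_0\geq1+e^{2u_0}$. Since $u_0\to+\infty$ at $a$, it suffices to show that $u\geq u_0$ on $U\setminus(D\cup D')$.

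Let $f=(u_0-u)_+$ on this set, and $f=0$ on $D\cup D'$. By Kato's inequality,
$$\Delta f\geq(e^{2f}-1)e^{2u}\geq2f^2e^{2u}.$$
Being subharmonic and locally bounded, $f$ is in $W^{1,2}_{loc}(U)$. Fix $p_0\in U$ and an integer $k\geq1$, and let $\chi=(1-d_h(p_0,\cdot)/k)_+$. This function has compact support by completeness. Testing against $\chi^{2k+4}f^k$ gives, for $v=\chi^2f$,
$$2\int v^{k+2}\,dA_h\leq\frac1k\int f^{k+1}|\nabla\chi^{k+2}|_h^2\,dA_h\leq\frac{(k+2)^2}{k^3}\int v^{k+1}\,dA_h .$$
By H\"older's inequality and (M2),
$$\|v\|_{L^{k+2}(dA_h)}\leq\frac{(k+2)^2}{2k^3}(2\pi\cosh k)^{1/(k+2)}\longrightarrow0\qquad(k\to\infty).$$
So $f=0$ almost everywhere on the component of $p_0$, hence everywhere on it.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:hn}]
Let $\phi=\max(e^{-2u},1/(2n^2))$. By Lemma \ref{lm:blowup}, $\phi$ is upper semi-continuous, bounded, and constant near $E$. By Kato's inequality, the bounded function $v=-\frac12\log\phi$ satisfies $\Delta v\leq1+e^{2v}$ on the whole sphere. So $\phi\in W^{1,2}$, and
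\begin{equation}\label{eq:convex}
\Delta\phi\geq\frac{|\nabla\phi|^2}{\phi}-2\phi-2 .
\end{equation}
For a smooth positive function $\phi$, this inequality says exactly that $c/\phi$ has curvature at least $-1$.

The right-hand side is convex in $(\phi,\nabla\phi)$. So \eqref{eq:convex} is preserved when $\phi$ is averaged over rotations. Take a smooth, conjugation-invariant probability measure on $SO(3)$, supported within distance $\tau\leq1/n$ of the identity, and let $\phi'$ be the corresponding average. It is smooth. For small $\tau$ it equals $1/(2n^2)$ near $E$, and $\phi'\geq\phi-1/(2n^2)$ because $\Delta\phi$ is bounded from below.

Set $h_n=c/(\phi'+1/(2n^2))$. Adding the constant makes \eqref{eq:convex} strict, so $K_n>-1$. Properties (1) and (2) hold by construction, and (3) follows from Lemma \ref{lm:blowup}.
\end{proof}

Properties (1) and (3) imply that $u_n\to u$ pointwise. Moreover, if curves $\gamma_n$ converge uniformly to a curve $\gamma$ in $U$, then
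\begin{equation}\label{eq:lsc}
L_h(\gamma)\leq\liminf L_{h_n}(\gamma_n).
\end{equation}
Indeed, near $\gamma$, any continuous function smaller than $e^u$ is smaller than $e^{u_n}$ for large $n$, and $e^u$ is an increasing limit of such functions.

\subsection{A sequence of convex subsets}

Theorem \ref{tm:AP} provides compact, smooth, strictly convex subsets $\Omega_n$ and orientation-preserving isometries $x_n:(\CP^1,h_n)\to\partial\Omega_n$. We fix $p_0\in U$ and normalize by $x_n(p_0)=o$. After extraction, $\Omega_n\to\Omega$.

\begin{lemma}\label{lm:limit}
The subset $\Omega$ is solid or flat. A subsequence of $(x_n)$ converges, as in Lemma \ref{lm:compact}, to a homeomorphism $x:\CP^1\to\partial_0\Omega$ which maps $(U,h)$ isometrically onto $\partial\Omega$.
\end{lemma}

\begin{proof}
Choose three disjoint closed disks within $h$-distance $1$ of $p_0$. Their images under $x_n$ stay in a compact subset of $\HH^3$, and have areas bounded from below. By Lemma \ref{lm:proj}(3), these images do not accumulate on a line, so $\dim\Omega\geq2$. For the same reason they cannot be covered by two very small balls. So we can choose one point in each disk with uniformly separated images, and Lemma \ref{lm:compact} applies.

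Since $h_n\leq h$, the $x_n$ do not increase lengths on $(U,h)$. So on each component of $U$, the map $x$ either takes its values in $\HH^3$ or is constant. The second case is impossible. Hence $x(U)\subset\partial\Omega$, and $L(x\circ\gamma)\leq L_h(\gamma)$ for all curves $\gamma$ in $U$.

For the opposite inequality, assume that $x\circ\gamma$ is rectifiable. We use the Klein model and the notations of the last step of Lemma \ref{lm:compact}. Push the curve off $\Omega$ by the map $y\mapsto m+(1+\epsilon)(y-m)$. In the flat case, add the vertical displacement $\pm\epsilon(1-\mu(y))$, according to the sheet. The length of the new curve tends to $L(x\circ\gamma)$ as $\epsilon\to0$. If $\epsilon=\epsilon_n$ tends to $0$ slowly enough, this curve avoids $\Omega_n$. Its projection on $\Omega_n$ is then a curve $x_n\circ\gamma_n$ which is no longer.

We have $\iota_n\circ x_n\circ\gamma_n\to\iota\circ x\circ\gamma$ uniformly. (In the flat case the signs agree, because a point vertically above $\Omega_n$ projects to the upper part of $\partial\Omega_n$.) So $\gamma_n\to\gamma$, and \eqref{eq:lsc} gives $L_h(\gamma)\leq L(x\circ\gamma)$.

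It remains to show that $x(E)\subset S^2$. By completeness of $h$, a rectifiable path in $\partial\Omega$ which starts in $x(U)$ cannot leave it. So $x(U)$ is closed in $\partial\Omega$, and $x(\partial U)\subset S^2$. If an interior point of $E$ were mapped into $\HH^3$, a small disk around it would have bounded $h_n$-area, by Lemma \ref{lm:proj}(3). This contradicts $h_n=n^2c$ on $E$.
\end{proof}

\subsection{Conformality at infinity}

\begin{lemma}\label{lm:infinity}
The differential of $x$ is conformal or zero almost everywhere on $E$.
\end{lemma}

\begin{proof}
Let $t_n=t\circ x_n$. By Lemma \ref{lm:limit}, $t_n\to0$ uniformly on $E$. Let $N_n$ be the Euclidean exterior unit normal, and $\nu=x_n\cdot N_n$. Since $o\in\Omega_n$, we have $0\leq\nu<1$.

The function $\rho=\cosh d(o,\cdot)=1/t-1$ has hyperbolic Hessian equal to $\rho$ times the metric, and its hyperbolic normal derivative is $\nu/t$. Hence $\Delta_{h_n}\rho=2\rho-H\nu/t_n$ and $|\nabla\rho|^2_{h_n}=\rho^2-1-\nu^2/t_n^2$, where $H$ is the trace of the hyperbolic shape operator. This gives
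$$\Delta_{h_n}t_n=-2t_n^2+t_n\nu(H-2\nu).$$
We have $H\geq0$ everywhere, and $H\geq2\sqrt{1+K_n}\geq2$ on $E$. Using $h_n\leq n^2c$, we obtain, with respect to $c$,
\begin{equation}\label{eq:subharm}
\Delta t_n\geq-2n^2t_n(t_n+1_U),\qquad|\nabla\log t_n|\leq n .
\end{equation}
Moreover $|dx_n|^2=2n^2t_n^2$ on $E$.

Fix $R>1$. For $p\in E$, let $D$ and $D'$ be the disks of center $p$ and radii $R/n$ and $2R/n$. Multiplying \eqref{eq:subharm} by $t_n$ times the square of a cut-off function, and integrating, gives
$$\int_D|\nabla t_n|^2\leq4n^2\int_{D'}t_n^2\,(R^{-2}+t_n+1_U).$$
On $D'$ the function $t_n$ varies by a factor at most $e^{4R}$. So for large $n$, independently of $p$, we have $t_n\leq R^{-2}$ on $D'$. Let $E_n$ be the set of $p\in E$ such that $|D'\cap U|\leq e^{-8R}R^{-2}|D'\cap E|$. For $p\in E_n$ we obtain
$$\int_D|\nabla t_n|^2\leq CR^{-2}n^2\int_{D'\cap E}t_n^2\leq CR^{-2}\int_{D'}|dx_n|^2 .$$
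Summing over a maximal $R/n$-separated subset of $E_n$ gives $\int_{E_n}|\nabla t_n|^2\leq CR^{-2}$. By the Lebesgue density theorem $|E\setminus E_n|\to0$, and the $\nabla t_n$ are bounded in $L^2$. As $R$ is arbitrary, $\nabla t_n\to0$ in $L^1(E)$.

Let $(\partial_1,\partial_2)$ be a local oriented orthonormal frame, so that $\partial_2x_n=N_n\times\partial_1x_n$. Write $x_n=\nu N_n+x_n^\top$. Then $|\nabla t_n|=|x_n^\top||\partial_1x_n|$ and $1-\nu\leq1-\nu^2=2t_n+|x_n^\top|^2$. Therefore
$$|\partial_2x_n-x_n\times\partial_1x_n|\leq2t_n|\partial_1x_n|+2|\nabla t_n|\longrightarrow0\quad\text{in }L^1(E).$$
In the weak limit, $\partial_2x=x\times\partial_1x$ almost everywhere on $E$. Since $|x|=1$ on $E$, we also have $x\cdot\partial_1x=0$ almost everywhere on $E$. The lemma follows.
\end{proof}

\section{Relative positions of two convex subsets}\label{sc:position}

\subsection{Matched points}

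Two solid convex subsets $\Omega_1,\Omega_2$ \emph{overlap} if $W=\Omega_1\cap\Omega_2$ is solid. This is an open condition, under which $W$ depends continuously on the pair.

\begin{definition}
Let $\Omega_1,\Omega_2$ overlap. Points $y\in\partial_0\Omega_1$ and $z\in\partial_0\Omega_2$ are \emph{matched} if $z=\pi_W(y)$ or $y=\pi_W(z)$.
\end{definition}

Let $T$ be the boundary of $\ov\Omega_1\cup\ov\Omega_2$ in $\R^3$. Radial projection from an interior point of $W$ identifies $T$ with $S^2$. For $w\in T$ we set
$$a_i(w)=w\quad\text{if }w\in\ov\Omega_i,\qquad a_i(w)=\pi_W(w)\quad\text{otherwise}.$$

\begin{lemma}\label{lm:T}
Each $a_i$ is a continuous map of degree one from $T$ to $\partial_0\Omega_i$, depending continuously on $(\Omega_1,\Omega_2)$. The map $(a_1,a_2)$ is a bijection from $T$ onto the set of matched pairs.
\end{lemma}

\begin{proof}
We have $a_1=\mathrm{id}$ on $T\cap\ov\Omega_1$ and $a_1=\pi_W$ on $T\cap\ov\Omega_2$. These two closed sets cover $T$, which gives both continuity statements.

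Let $w\in T\setminus\ov\Omega_1$. The segment $(\pi_W(w),w]$ lies in $\ov\Omega_2\setminus\ov W$, so it avoids $\ov\Omega_1$. Hence $\pi_W(w)\in\partial\Omega_1$. Moving along these segments deforms the inclusion of $T$ to $a_1$ outside the interior of $W$, so $a_1$ has degree one. The same holds for $a_2$.

The pairs $(a_1(w),a_2(w))$ are matched. Conversely, a matched pair $(y,z)$ comes from exactly one $w$: the common value if $y=z$, and otherwise the one of the two points which is not in $\ov W$.
\end{proof}

\subsection{Matching three given pairs}

\begin{proposition}\label{pr:three}
Let $\Omega_1,\Omega_2$ be solid. Let $y_1,y_2,y_3\in\partial\Omega_1$ be distinct, and let $z_1,z_2,z_3\in\partial\Omega_2$ be distinct. Assume that, for $j\neq k$,
\begin{equation}\label{eq:H}
\begin{aligned}
&[y_j,y_k]\subset\partial\Omega_1\ \Longrightarrow\ d(y_j,y_k)>d(z_j,z_k),\\
&[z_j,z_k]\subset\partial\Omega_2\ \Longrightarrow\ d(z_j,z_k)>d(y_j,y_k).
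\end{aligned}
\end{equation}
Then there is $g\in G$ such that $g\Omega_1$ and $\Omega_2$ overlap, and $gy_j$ is matched with $z_j$ for $j=1,2,3$.
\end{proposition}

The proof is by deformation. We can assume that $o$ is interior to both subsets. In the Klein model, let $\mu_i$ be the gauge function of $\ov\Omega_i$, and for $s\in[0,1]$ put
$$\ov\Omega_1^s=\{(1-s)\mu_1+s|\cdot|\leq1\},\qquad\ov\Omega_2^s=\{(1-s)\mu_2+2s|\cdot|\leq1\}.$$
Then $\Omega_i^0=\Omega_i$, while $\Omega_1^1=\HH^3$ and $\Omega_2^1$ is a compact ball centered at $o$. For $s>0$ the boundaries contain no segment. Let $y_j^s\in\partial_0\Omega_1^s$ and $z_j^s\in\partial_0\Omega_2^s$ be the points on the rays from $o$ through $y_j$ and $z_j$. The $z_j^s$ stay in a compact subset of $\HH^3$.

\begin{lemma}\label{lm:proper}
Let $\mathcal S$ be the set of $(s,g)\in[0,1]\times G$ such that $g\Omega_1^s$ and $\Omega_2^s$ overlap, and $gy_j^s$ is matched with $z_j^s$ for all $j$. Then $\mathcal S$ is compact.
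\end{lemma}

\begin{proof}
Let $(s_n,g_n)\in\mathcal S$ with $s_n\to s$. Write $y_j^n,z_j^n$ for the points at time $s_n$, and $W_n=g_n\Omega_1^{s_n}\cap\Omega_2^{s_n}$. After extraction, each index $j$ is of one of the following types for all $n$:
$$\text{(a)}\quad z_j^n=\pi_{W_n}(g_ny_j^n),\qquad\qquad\text{(b)}\quad g_ny_j^n=\pi_{W_n}(z_j^n).$$

The distance $d(o,W_n)$ is bounded. This is clear if some index has type (a). If all have type (b) and $d(o,W_n)\to\infty$ along a subsequence, the contraction property gives $d(y_1^n,y_2^n)\to0$, which is false. So we can assume that $W_n$ converges to a convex subset $W_\infty$, of any dimension.

Suppose that $g_n$ leaves every compact subset of $G$. After extraction there are $\xi,\xi'\in S^2$ such that $g_n\to\xi$ locally uniformly on $\ov\BB\setminus\{\xi'\}$. So $g_ny_j^n\to\xi$ for at least two indices. These have type (a), since the points $\pi_{W_n}(z_j^n)$ stay bounded in $\HH^3$. Then $z_j^s=\pi_{W_\infty}(\xi)$ for two indices, a contradiction. We can therefore assume that $g_n\to g$.

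If $g\Omega_1^s$ and $\Omega_2^s$ overlap, their intersection is $W_\infty$ and $(s,g)\in\mathcal S$. Otherwise $W_\infty$ lies in the boundary of both. Two indices $j\neq k$ have the same type. If it is (a), then $[z_j^s,z_k^s]\subset W_\infty\subset\partial\Omega_2^s$, which forces $s=0$. But $d(z_j,z_k)\leq d(y_j,y_k)$ because the projection is $1$-Lipschitz, and this contradicts \eqref{eq:H}. Type (b) is excluded in the same way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:three}]
Let $\mathcal O\subset[0,1]\times G\times(S^2)^3$ be the open set of $(s,g,\theta)$ such that $g\Omega_1^s$ and $\Omega_2^s$ overlap. Consider $W,T,a_1,a_2$ for this pair. In the Klein model, let $w_j\in T$ be the point seen in the direction $\theta_j$ from the barycenter of $W$. Define a continuous map $\Phi:\mathcal O\to(S^2)^6$ by
$$\Phi_s(g,\theta)=\Big(\widehat{g^{-1}a_1(w_j)},\ \widehat{a_2(w_j)}\Big)_{j=1,2,3}.$$
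Each $\Phi_s$ is a map between manifolds of dimension $12$. By Lemma \ref{lm:T}, the preimage under $\Phi$ of the point $\omega=(\hat y_j,\hat z_j)_j$ is a closed subset of $\mathcal S\times(S^2)^3$, so it is compact. The Brouwer degree of $\Phi_s$ over $\omega$ is therefore defined and independent of $s$.

For $s=1$ we have $T=S^2$, and $W$ is a ball centered at $o$. So $\Phi_1(g,\theta)=(g^{-1}\theta_j,\theta_j)_j$. Since $G$ acts simply transitively on triples of distinct points, $\omega$ has a single preimage, near which $\Phi_1$ is a homeomorphism. The degree is thus $\pm1$. Hence $\omega$ is in the image of $\Phi_0$.
\end{proof}

\subsection{Counting coincidences}

Let now $x_1,x_2$ be two realizations of the same boundary data $(U,h)$, with $\Omega_1,\Omega_2$ solid and overlapping. We take $o$ in the interior of $W$, and write $E=\CP^1\setminus U$.

A \emph{coincidence} is a point $p\in\CP^1$ such that $x_1(p)$ and $x_2(p)$ are matched. It is \emph{strict} if $x_1(p)\neq x_2(p)$. In that case one of the two points is the projection of a point outside $\ov W$. It therefore lies in $\HH^3$, and $p\in U$.

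\begin{proposition}\label{pr:two}
There are at most two strict coincidences.
\end{proposition}

Put $q_i=x_i^{-1}\circ a_i:T\to\CP^1$. By Lemma \ref{lm:T}, coincidences correspond bijectively to the points of $T$ where $q_1=q_2$. The \emph{index} of an isolated coincidence is the local degree of $q_1-q_2$, computed in a complex coordinate on $\CP^1$. If all coincidences are isolated, the Lefschetz coincidence formula gives
\begin{equation}\label{eq:lefschetz}
\sum\text{indices}=\deg q_1+\deg q_2=2 .
\end{equation}
In dimension two, $q_1-q_2$ and $q_2-q_1$ have the same local degree. So the index is symmetric in $x_1,x_2$. The proposition will follow from three lemmas.

\begin{lemma}\label{lm:strict}
A strict coincidence is isolated and has index $1$.
\end{lemma}

\begin{proof}
By symmetry we can assume that $w=x_1(p)\notin\Omega_2$. Near $w$, $T$ coincides with $\partial\Omega_1$, the map $q_1=x_1^{-1}$ is an orientation-preserving homeomorphism, and $q_2=\varphi\circ q_1$ with $\varphi=x_2^{-1}\circ\pi_W\circ x_1$. So we need the fixed point index of $\varphi$ at $p$.

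Both $x_i$ preserve lengths, and $w$ is at positive distance from $W$. Hence there is $\lambda<1$ such that $d_h(p,\varphi(p'))\leq\lambda\,d_h(p,p')$ for $p'$ near $p$. In particular the fixed point is isolated.

For small $r$, choose a Jordan curve $\sigma$ around $p$ in the region $\lambda r<d_h(p,\cdot)<r$. For instance, take a component of a regular level set of a smooth approximation of $d_h(p,\cdot)$. The ball of radius $\lambda r$ is connected and misses $\sigma$, so it lies inside $\sigma$. Thus $\varphi(\sigma)$ lies in the open Jordan domain bounded by $\sigma$, where it can be contracted to $p$. So $\mathrm{id}-\varphi$ has degree $1$ on $\sigma$.
\end{proof}

\begin{lemma}\label{lm:ideal}
Let $p\in E$ be a coincidence which is regular for $x_1$ and $x_2$, with $dx_1(p)\neq dx_2(p)$. Then $p$ is isolated and has index $1$.
\end{lemma}

\begin{proof}
Let $\xi=x_1(p)=x_2(p)$ and $L_i=dx_i(p)$. By regularity, $t(y)=o(|y-\xi|)$ as $y\to\xi$ in $\partial_0\Omega_1\cup\partial_0\Omega_2$. Lemma \ref{lm:proj}(1), applied to $W$, gives
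$$|a_i(w)-w|\leq4\,t(a_i(w))=o(|a_i(w)-\xi|)$$
as $w\to\xi$ in $T$. So in local complex coordinates, using $\hat w$ as a chart on $T$,
$$q_1(w)-q_2(w)=(L_1^{-1}-L_2^{-1})(\hat w-\xi)+o(|\hat w-\xi|).$$
The linear part is complex-linear and non-zero.
\end{proof}

\begin{lemma}\label{lm:generic}
Assume $U\neq\emptyset$. There are $k\in G$ arbitrarily close to the identity such that every coincidence of $(k\circ x_1,x_2)$ either is strict or satisfies the hypothesis of Lemma \ref{lm:ideal}.
\end{lemma}

\begin{proof}
Use an upper half-space model with $\infty\notin\partial_\infty\Omega_2$, and take $k(y)=\lambda y+b$ with $\lambda>0$ and $b\in\C$. These maps act simply transitively on $\HH^3$. So for $p\in U$, the equation $kx_1(p)=x_2(p)$ determines $(\lambda,b)$ as a locally Lipschitz function on the convex surface $\partial\Omega_1$. The image of this function is a null set in $\R^3$. We can therefore fix $\lambda$ close to $1$ such that, for almost all $b$, the equation has no solution in $U$.

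For $p\in E$ the equation reads $f(p)=b$. Here $f=\hat x_2-\lambda\hat x_1$ is defined on the open set where $\hat x_1,\hat x_2\neq\infty$, the radial projections being taken from $o$. By Lemmas \ref{lm:regular} and \ref{lm:lusin}, $f$ maps the points of $E$ which are not regular for both $x_i$ to a null set. It also maps to a null set the points where it is differentiable with $df=0$, by the usual covering argument. At a regular solution, $df(p)=dx_2(p)-d(k\circ x_1)(p)$. So almost every $b$ is suitable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:two}]
Suppose that there are three strict coincidences. By Lemma \ref{lm:strict}, they lie in disjoint small disks of $T\simeq S^2$ on whose boundaries $q_1-q_2$ has degree $1$. These degrees do not change when $x_1$ is replaced by $k\circ x_1$, with $k$ close to the identity. So $(k\circ x_1,x_2)$ has at least three coincidences. If $k$ is given by Lemma \ref{lm:generic}, all its coincidences are isolated and have index $1$. This contradicts \eqref{eq:lefschetz}.
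\end{proof}

Finally, a non-strict coincidence in $U$ can be made strict.

\begin{lemma}\label{lm:push}
Let $p\in U$ satisfy $x_1(p)=x_2(p)$. There are $k\in G$ arbitrarily close to the identity such that $p$ is a strict coincidence of $(x_1,k\circ x_2)$.
\end{lemma}

\begin{proof}
Let $y=x_1(p)$, and let $\Pi\supset\Omega_2$ be a closed half-space with $y\in\partial\Pi$. Translate it by $\epsilon$ along the inner normal at $y$, to obtain $\Pi_\epsilon\subset\Pi$. Let $z$ be the projection of $y$ on $\Omega_1\cap\Pi_\epsilon$.

The segment from $y$ to an interior point of $W$ lies in $\Omega_1$ and enters the interior of $\Pi$. So $z$ exists for small $\epsilon$, and $z\to y$ as $\epsilon\to0$. We have $z\neq y$, and $z\in\partial\Pi_\epsilon$ because $[y,z]\subset\Omega_1$.

Choose $k$ close to the identity with $k\Pi=\Pi_\epsilon$ and $ky=z$. Then $z\in\Omega_1\cap k\Omega_2\subset\Omega_1\cap\Pi_\epsilon$. So $z=kx_2(p)$ is also the projection of $y=x_1(p)$ on $\Omega_1\cap k\Omega_2$.
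\end{proof}

\section{Proofs of the main results}\label{sc:proofs}

\subsection{Uniqueness for solid subsets}

Let $x_1,x_2$ be two solid realizations of $(U,h)$, in any relative position. For $p,p'\in U$ put
$$\delta(p,p')=d(x_1(p),x_1(p'))-d(x_2(p),x_2(p')).$$

\begin{lemma}\label{lm:triple}
Among any three points $p_1,p_2,p_3\in U$, there are two with $\delta(p_j,p_k)=0$.
\end{lemma}

\begin{proof}
Suppose not, and put $y_j=x_1(p_j)$ and $z_j=x_2(p_j)$. If $[y_j,y_k]\subset\partial\Omega_1$, its image under $x_2\circ x_1^{-1}$ is a curve of the same length from $z_j$ to $z_k$. So $d(z_j,z_k)\leq d(y_j,y_k)$, and the inequality is strict because $\delta\neq0$. By symmetry \eqref{eq:H} holds. By Proposition \ref{pr:three}, after moving $x_1$, the subsets overlap and the three $p_j$ are coincidences.

At most one of them is not strict, since two such points would have $\delta=0$. By Proposition \ref{pr:two} exactly one is not strict, say $p_3$. Choose $k$ very close to the identity as in Lemma \ref{lm:push}. Since $p_1$ and $p_2$ have index $1$, the pair $(x_1,k\circ x_2)$ has coincidences near both, and these are strict by continuity. Together with $p_3$, they contradict Proposition \ref{pr:two}.
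\end{proof}

\begin{proposition}\label{pr:solid}
There is $g\in G$ such that $x_2=g\circ x_1$.
\end{proposition}

\begin{proof}
If $U=\emptyset$, both $x_i$ are conformal homeomorphisms onto $S^2$, and the result is clear. Assume that $U\neq\emptyset$.

There are open disks $P,Q\subset U$ such that $\delta=0$ on $P\times P$ and on $Q\times Q$, and such that for each $p\in U$ the function $\delta(p,\cdot)$ vanishes on $P$ or on $Q$. If $\delta\equiv0$, any disks will do. Otherwise choose them with $\delta\neq0$ on $P\times Q$, and apply Lemma \ref{lm:triple}.

Since $\delta=0$ on $P\times P$, there is an isometry $g_P$ of $\HH^3$ with $g_P\circ x_1=x_2$ on $P$. If $x_2(P)$ lies in a plane, this plane supports both $g_P\Omega_1$ and $\Omega_2$. We then choose $g_P$ so that they are on the same side of it. In all cases the two subsets have a common interior point, so they induce the same orientation on $x_2(P)$. Hence $g_P\in G$.

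If $\delta(p,\cdot)=0$ on $P$, the points $g_Px_1(p)$ and $x_2(p)$ have the same distance to each point of $x_2(P)$. They cannot be on opposite sides of a plane containing $x_2(P)$, so they are equal. Define $g_Q$ in the same way. The closed sets
$$A_P=\{g_P\circ x_1=x_2\},\qquad A_Q=\{g_Q\circ x_1=x_2\}$$
then cover $\ov U$.

They also cover each component $V$ of $\CP^1\setminus\ov U$. Indeed, choose complex coordinates on $S^2$ which are bounded on $\partial_\infty\Omega_1$ and on $\partial_\infty\Omega_2$ respectively. On $\ov V$, an equation $g\circ x_1=x_2$ takes the form $f_g=0$, where $f_g=(\alpha x_1+\beta)-x_2(\alpha'x_1+\beta')$ is continuous on $\ov V$ and holomorphic on $V$. The product $f_{g_P}f_{g_Q}$ vanishes on $\partial V$, hence on $V$.

So $A_P\cup A_Q=\CP^1$, and we are done if $g_P=g_Q$. Otherwise $x_1(A_P\cap A_Q)$ is fixed by $g_P^{-1}g_Q$, so it lies in the closure of a geodesic. This closure meets $\partial_0\Omega_1$ in an arc or in at most two points, and the complement of such a set is connected and dense. Therefore $A_P$ or $A_Q$ is all of $\CP^1$.
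\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{tm:main}]
\emph{Existence.} If $U=\emptyset$, take $\Omega=\HH^3$. Otherwise, take the homeomorphism $x\in W^{1,2}$ of Lemma \ref{lm:limit}. Its differential is conformal almost everywhere on $U$, since $x$ preserves lengths for the conformal metric $h$. Lemma \ref{lm:infinity} gives conformality on the complement. So $x$ is a realization.

\emph{Uniqueness.} By Proposition \ref{pr:solid}, we can assume that $\Omega_2$ is flat. By the proof of Proposition \ref{pr:param}, the preimage of the fold under $x_2$ is a round circle $S$. It contains $\CP^1\setminus U$, the reflection $\sigma$ in $S$ is an isometry of $(U,h)$, and $h$ is hyperbolic off $S$. By (M4), all extreme points of $\ov\Omega_1$, in the Klein model, lie in $x_1(S)$.

Suppose that $\Omega_1$ is solid. Composing $x_1\circ\sigma$ with a reflection of $\HH^3$ gives another solid realization of $(U,h)$. By Proposition \ref{pr:solid}, $x_1\circ\sigma=\tau\circ x_1$ for an orientation-reversing isometry $\tau$. Then $x_1(S)$ is fixed by $\tau$, so it lies in the closure of a plane. So does $\ov\Omega_1$, a contradiction.

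Hence $\Omega_1$ is flat, and its fold corresponds to a round circle $S'$. Since $\ov\Omega_1$ has at least three extreme points, $S'=S$. On one of the disks bounded by $S$, the maps $x_1,x_2$ are isometries onto open convex subsets of hyperbolic planes. So they differ there by an element of $G$, and therefore everywhere, by continuity and symmetry.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cr:weak}]
Let $x'$ be a weak realization of $(U,h)$, and $x$ a conformal parameterization of the same full boundary. Then $\psi=x^{-1}\circ x'$ is conformal off $\partial U$. By Proposition \ref{pr:param}, it is well defined up to a M\"obius transformation, and $x$ realizes $(\psi(U),\psi_*h)$.

Conversely, given $\psi$, let $x_\psi$ realize the boundary data $(\psi(U),\psi_*h)$. Then $x_\psi\circ\psi$ is a weak realization of $(U,h)$. The two constructions are mutually inverse by Theorem \ref{tm:main}.
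\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:gluing}]
A quasisymmetric homeomorphism is the conformal welding of a quasicircle $J$ \cite{LV}. Let $h$ be the complete conformal metric of curvature $K$ on $\CP^1\setminus J$. The convex subsets with the given gluing map are exactly the weak realizations of $(\CP^1\setminus J,h)$. Quasicircles are conformally removable \cite{LV}, so Corollary \ref{cr:weak} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:manifolds}]
For the two metrics, the universal cover of $M$ develops onto solid convex subsets $\Omega_1,\Omega_2$, on which $\Gamma=\pi_1M$ acts properly and cocompactly. The identity of $M$ lifts to an equivariant homeomorphism $F:\Omega_1\to\Omega_2$, which is an isometry from $\partial\Omega_1$ to $\partial\Omega_2$. Being a quasi-isometry, it extends to a homeomorphism of the closures.

Let $x_i$ be a conformal parameterization of $\partial_0\Omega_i$. By Proposition \ref{pr:param}, it conjugates $\Gamma$ to a group $\Gamma_i$ of M\"obius transformations. This group is discrete, with domain of discontinuity $x_i^{-1}(\partial\Omega_i)\neq\emptyset$.

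By cocompactness, for each $\xi\in\partial_\infty\Omega_i$ there are $\gamma_n\in\Gamma$ and points $a\neq b$ such that $\gamma_n\xi\to a$, while $\gamma_ny\to b$ for all other $y\in\partial_0\Omega_i$. This property is invariant under topological conjugacy. So all limit points of $\Gamma_i$ are conical, and $\Gamma_i$ is convex co-compact \cite{BM}.

The homeomorphism $\psi=x_2^{-1}\circ F\circ x_1$ conjugates $\Gamma_1$ to $\Gamma_2$, and is conformal on the domain of discontinuity. By Marden's isomorphism theorem \cite{marden}, such a conjugacy between convex co-compact groups is a M\"obius transformation. (If $\Gamma$ is elementary, the limit set has at most two points and this is immediate.) So $x_1$ and $F\circ x_1$ realize the same boundary data, and $F$ agrees on $\partial_0\Omega_1$ with some $g\in G$. This isometry is equivariant and descends to $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:cantor}]
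Let $E\subset\C$ be a Cantor set of positive area, $U=\CP^1\setminus E$, and $h$ the hyperbolic metric of $U$. For $s\in[0,1)$, let $\psi_s$ be a quasiconformal map with Beltrami coefficient $s1_E$, and let $\Omega_s$ realize $(\psi_s(U),\psi_{s*}h)$. Then $\partial\Omega_s$ is isometric to $(U,h)$, and $\partial_\infty\Omega_s$ is a Cantor set. By (M4), $\Omega_s$ is the convex hull of this set.

If $\Omega_s$ and $\Omega_{s'}$ are congruent, Proposition \ref{pr:param} gives a M\"obius or anti-M\"obius map $m$ such that $\psi_{s'}^{-1}\circ m\circ\psi_s$ restricts to an isometry of $(U,h)$. Since $U$ is dense, $s$ and this isometry determine $s'$. The isometry group of $(U,h)$ is discrete, hence countable. So each congruence class contains $\Omega_s$ for only countably many $s$.
\end{proof}

\end{document}
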